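\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[british]{babel}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}

\title{Clique immersions in graphs of large chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lescure and Meyniel, and independently Abu-Khzam and Langston, conjectured that every graph of chromatic number $k$ immerses $K_k$. We prove that every such graph immerses a clique of order $(6/7-o(1))k$. Equivalently, graphs with no $K_t$-immersion are $(7/6+o(1))t$-colourable, which improves the bound $3.54t+3$ of Gauthier, Le and Wollan. We also prove that the optimal asymptotic constant is determined by clique blow-ups of fixed graphs. Hence the asymptotic form of the conjecture is equivalent to a statement about multicommodity flows in weighted graphs.
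\end{abstract}

\section{Introduction}

The conjectures of Hadwiger and of Haj\'os asked whether a graph of chromatic number $k$ must contain $K_k$ as a minor or as a subdivision, respectively. The second was refuted by Catlin \cite{cat}; see \cite{opw} for recent developments on the first. This paper concerns the version of the question for edge-disjoint paths. A \emph{$K_t$-immersion} in a graph $G$ consists of $t$ distinct \emph{branch vertices} and pairwise edge-disjoint paths, one joining each two of them. The paths may pass through other branch vertices. Let $\im(G)$ be the largest $t$ for which $G$ has a $K_t$-immersion.

\begin{conj}[Lescure and Meyniel \cite{lm}, Abu-Khzam and Langston \cite{al}]\label{conj}
Every graph $G$ satisfies $\im(G)\ge\chi(G)$.
\end{conj}

The conjecture holds for $\chi(G)\le7$ \cite{dkmo}, and Dahlke \cite{dah} recently proved it for graphs of independence number two (see also \cite{dw}). For general graphs, DeVos, Dvo\v r\'ak, Fox, McDonald, Mohar and Scheide \cite{devos} showed that minimum degree $200t$ forces a $K_t$-immersion. Dvo\v r\'ak and Yepremyan \cite{dy} lowered this to $11t+7$, and Gauthier, Le and Wollan \cite{glw} to $7t+7$. The last paper also shows that chromatic number $3.54t+4$ suffices. Even for the weaker conjecture $\im(G)\ge |G|/\alpha(G)$ of \cite{bqsz}, the recent bound of Bustamante \cite{bus} loses a factor of about two.

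Our starting point is the theorem of Liu, Wang and Yang \cite{lwy}, who used sublinear expanders to prove Conjecture~\ref{conj} asymptotically for graphs excluding a fixed complete bipartite subgraph. We come within a factor $7/6$ of the conjecture with no assumption on the graph.

\begin{theorem}\label{main}
For every $\ep>0$ there is $k_0$ such that every graph $G$ with $\chi(G)\ge k_0$ contains a clique immersion of order at least $(6/7-\ep)\chi(G)$.
\end{theorem}

The constant comes entirely from a flow problem. A \emph{weighted graph} is a finite graph $H$ with positive vertex weights $w$. Each edge $uv$ has \emph{capacity} $w(u)w(v)$. To \emph{split} a vertex $v$ is to replace it by pairwise adjacent \emph{parts}, which inherit its neighbours and whose weights sum to $w(v)$; parts of weight zero are discarded. A \emph{refinement} is obtained by splitting vertices. A vertex set $T$ is \emph{routable} if some multicommodity flow, within the capacities, sends $w(u)w(v)$ units between every two distinct $u,v\in T$.

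Let $\im_f(H,w)$ be the supremum of $w(T)$ over the routable sets of all refinements. Let $\chi_f(H,w)$ be the minimum of $\sum_I\lambda_I$ over all \emph{fractional colourings}, that is, non-negative weights $\lambda_I$ on independent sets with $\sum_{I\ni v}\lambda_I\ge w(v)$ for all $v$. Put
\[
\gamma=\sup_{(H,w)}\frac{\chi_f(H,w)}{\im_f(H,w)}.
\]
A single vertex shows that $\gamma\ge1$. A \emph{clique blow-up} of $H$ replaces each vertex by a clique and each edge by a complete bipartite graph.

\begin{theorem}\label{reduction}
For every $\ep>0$ there is $k_0$ such that $\im(G)\ge(1/\gamma-\ep)\chi(G)$ whenever $\chi(G)\ge k_0$. The constant $1/\gamma$ cannot be increased, even for clique blow-ups of fixed graphs. In particular, Conjecture~\ref{conj} is asymptotically true if and only if $\gamma=1$.
\end{theorem}

We expect that $\gamma=1$, but can only prove $\gamma\le7/6$. Thus the asymptotic conjecture itself remains open.

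\medskip

The proofs in \cite{devos,dy,glw} split off edges until a dense graph appears. We use expanders, as in \cite{lwy}, but only to show that a critical counterexample breaks into pieces of order $O(\chi)$. Inside these pieces we route along the classes of an optimal fractional colouring. In spirit, Theorem~\ref{reduction} is a counterpart of the reduction of the linear Hadwiger conjecture to small graphs by Delcourt and Postle \cite{dp}, here with no loss in the constant.

\medskip

Section~\ref{prelim} collects tools and sketches the argument. Section~\ref{sec-frac} bounds $\gamma$. Sections~\ref{sec-dense} and~\ref{sec-sparse} treat dense and general graphs, respectively, and together prove Theorem~\ref{reduction}.

\section{Preliminaries and notation}\label{prelim}

Graphs are finite and simple unless called multigraphs. We write $|G|$ for the order of $G$, $N[v]$ for a closed neighbourhood, $\partial_G(S)$ for the set of edges leaving $S$, and $x_+=\max\{x,0\}$. Logarithms are natural. We will often use that a cut function $f$ satisfies
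\begin{equation}\label{sub}
f(A)+f(B)\ge f(A\cap B)+f(A\cup B),\qquad f(A)+f(B)\ge f(A\setminus B)+f(B\setminus A).
\end{equation}

\subsection{Tools and the main lemma}

\begin{theorem}[\cite{glw}]\label{thm-glw}
Every graph of minimum degree at least $7t+7$ has a $K_t$-immersion.
\end{theorem}

\begin{theorem}[Kahn \cite{kahn}]\label{thm-kahn}
For all $r$ and $\xi>0$ there is $\zeta>0$ with the following property. Suppose a hypergraph with edges of size at most $r$ has a fractional matching of total weight $W$, in which the edges containing any two given vertices have total weight less than $\zeta$. Then it has a matching of size at least $(1-\xi)W$.
\end{theorem}

It will always be enough to connect most pairs of branch vertices.

\begin{lemma}\label{clean}
Let $b$ be a positive integer. If $G$ has $t$ vertices of which all but at most $b^2$ pairs are joined by pairwise edge-disjoint paths, then $\im(G)\ge t-6b$.
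\end{lemma}

\begin{proof}
Discard the at most $2b$ vertices lying in more than $b$ missing pairs, and reserve $4b$ of the others. Treat the missing pairs $uv$ among the rest in turn, joining $u$ to $v$ by two unused paths through a reserved vertex. Each of $u,v$ rules out fewer than $2b$ reserved vertices, so this is always possible.
\end{proof}

Our main lemma is the following. Together with Theorem~\ref{reduction} it gives Theorem~\ref{main}.

\begin{lemma}\label{gamma}
We have $\gamma\le7/6$.
\end{lemma}

\subsection{Outline of the proof}

For Lemma~\ref{gamma}, we take a lightest set $X$ meeting all independent sets that are tight for an optimal dual solution. If $X$ is light, many colour classes meet it only once, and each of these can send flow to the whole of $X$. If $X$ is heavy, then all degrees are large, and we place the branch vertices in a set that no small cut divides.

For Theorem~\ref{reduction}, the regularity lemma transfers the definition of $\gamma$ to random subsets of graphs of order $O(k)$. Next, a $k$-critical graph containing an expander of order much larger than $k$ immerses a clique of order almost $k$. So a counterexample has random partitions into sets of order $O(k)$ that cut few edges. We divide the vertices and colours into batches, use a fresh partition for each batch, and repair the few conflicts greedily.

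\section{Fractional immersions in weighted graphs}\label{sec-frac}

Let $(H,w)$ have $\chi_f(H,w)=1$. By duality there is $y\ge0$ with $\sum_vw(v)y(v)=1$ and $y(I)\le1$ for every independent set $I$. Deleting the vertices with $y(v)=0$ preserves $\chi_f$ and does not increase $\im_f$, so we assume $y>0$. Call an independent set $I$ \emph{tight} if $y(I)=1$. An optimal fractional colouring uses only tight sets and covers each $v$ exactly $w(v)$ times. A \emph{transversal} is a set meeting every tight set.

\begin{lemma}\label{light}
If there is a transversal of weight at most $53/35$, then $\im_f(H,w)\ge6/7$.
\end{lemma}

\begin{lemma}\label{degree}
Every weighted graph with $w(N[v])\ge\delta$ for all $v$ has $\im_f\ge17\delta/30$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{gamma}]
As $y>0$, tight sets are maximal independent sets, so every $N[v]$ is a transversal. If Lemma~\ref{light} does not apply, Lemma~\ref{degree} gives $\im_f(H,w)\ge\frac{17}{30}\cdot\frac{53}{35}>\frac67$.
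\end{proof}

\subsection{A light transversal: proof of Lemma~\ref{light}}

Let $X$ be a transversal of minimum weight. Call a tight set \emph{single}, \emph{double} or \emph{multiple} if it meets $X$ in one, two or more than two vertices. Choose an optimal fractional colouring $\lambda$ giving the largest possible total weight to single sets. Its \emph{classes} are the sets $I$ with $\lambda_I>0$.

Split the vertices so that the classes become disjoint and $w(v)=\lambda_I$ for $v\in I$. Parts inherit the value of $y$ and membership of $X$. Then $X$ is still a minimum transversal, since the original vertices wholly contained in a transversal of the refinement form a transversal of the original graph.

Let $a,\rho_2,\rho_3$ be the total $\lambda$-weights of the single, double and multiple classes. We have $a+\rho_2+\rho_3=1$ and $w(X)\ge1+\rho_2+2\rho_3$, so
\begin{equation}\label{excess}
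\rho_2+2\rho_3\le18/35,\qquad a\ge17/35.
\end{equation}

Paths alternating between one independent set and the rest of the graph are also used in \cite{bus,dah}. Here the minimality of $X$ supplies the cut condition that they need.

\begin{claim}\label{star}
Let $J$ be a class with $J\cap X=\{x\}$. There is a flow from $x$ delivering $w(v)$ to each $v\in X\setminus\{x\}$, which uses only edges meeting $J$, and in which at most $w(z)$ units enter each $z\notin J$.
\end{claim}

\begin{proof}
Otherwise, by the max-flow min-cut theorem, some set $C$ disjoint from $J$ with $w(C)<w(X\setminus\{x\})$ meets every path from $x$ to $X\setminus\{x\}$ in the graph of edges meeting $J$. Let $R$ be the set of vertices reachable from $x$ in that graph after deleting $C$. Thus $R\cap X=\{x\}$.

As $C\cup\{x\}$ is lighter than $X$, some tight set $I$ avoids it. No edge of $H[I\cup J]$ leaves $R$. Hence $(I\cap R)\cup(J\setminus R)$ and $(J\cap R)\cup(I\setminus R)$ are independent. Their $y$-weights sum to $2$, so both are tight. But the first avoids $X$, a contradiction.
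\end{proof}

Let $q=13/18$. The \emph{candidates} of a double class are its two vertices in $X$, and we set $p_b=q/2$ for each of them. In a multiple class we choose three vertices of $X$ as candidates and set $p_b=q/3$. Split each candidate $b$ into $b^+$ and $b^-$, of weights $p_bw(b)$ and $(1-p_b)w(b)$. For any other vertex $z$ write $z^-=z$ and $p_z=0$. Let $A$ be the set of vertices of $X$ in single classes, and let $T$ consist of $A$ and all the $b^+$. Then
\[
w(T)=a+q(1-a)\ge6/7.
\]
We show in three steps that $T$ is routable.

\medskip\noindent\textbf{Step 1: edges meeting single classes.}
For each $x\in A$, multiply the flow of Claim~\ref{star} by $w(x)/2$. It then uses at most half the capacity of any edge, and each edge is used by at most two of these flows. The flows from $x,x'\in A$ together meet the demand between $x$ and $x'$.

No flow passes through a candidate $b$, as $b$ is saturated by the flow ending there. On each edge entering $b$, direct the fraction $2p_b$ of this flow to $b^+$ and the rest to $b^-$. This respects the capacities, because only one of the flows uses that edge. It meets the demand between $x$ and $b^+$, and leaves a \emph{spare} flow of value $(\frac12-p_b)w(b)w(x)$ between $b^-$ and each $x\in A$.

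\medskip\noindent\textbf{Step 2: the other edges.}
Let $I,J$ be non-single classes, and measure flow in units of $\lambda_I\lambda_J$. For each candidate $b\in I$ we meet part of the demand between $b^+$ and the rest of $T$ in $J$. An amount equal to the unmet part is sent from $b^+$ to a vertex $c^-$, where $c$ is a candidate. Only edges between parts of $I$ and parts of $J$ are used.

If $I=J$, send $p_b(q-p_b)$ along the edge $b^+b^-$.

Suppose $I\ne J$ are both double. Every component of $H[I\cup J]$ contains equally many vertices of $I\cap X$ and $J\cap X$. Indeed, a Kempe change on any other component would produce a tight set avoiding $X$, or increase the weight of the single sets. Suppose first that all four candidates lie in one component. Independently in each of the two classes, select at most one candidate, taking $b$ with probability $p_b$. When two are selected, join them by a path in $H[I\cup J]$, using $b^+$ for a selected vertex $b$ and $z^-$ for every other vertex $z$. Each edge is used with probability at most its capacity, so the average of these paths meets all four demands. If instead the candidates lie in two components, call the two in each component \emph{partners}, and fix a path between them in that component.

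Suppose $I\ne J$ are not both double. Each candidate picks a neighbour in the other class, which is possible because classes are maximal. Two candidates that pick each other are \emph{partners}, and their path is the edge between them.

Along the path between partners $b,c$, send $p_bp_c$ from $b^+$ to $c^+$, send $p_b(q-p_c)$ from $b^+$ to $c^-$, and send $p_c(q-p_b)$ from $c^+$ to $b^-$. As $q\le1$, this is within the capacities. If $b$ picked $z$ but has no partner, meet any demand between $b^+$ and $z^+$ on the edge joining them, and send $p_b(q-p_z)$ along $b^+z^-b^-$. This is feasible because $p_b\le1/2$ and no other candidate uses $bz$.

\medskip\noindent\textbf{Step 3: joining up in $A$.}
Let $b\in I$ be a candidate. In Step 2 the pair $I,J$ sends to $b^-$ at most $q^2/4$ units if both classes are double, at most $q^2/2$ if only $I$ is double, and at most $q^2/3$ if $I$ is multiple. Sum over $J$ and divide by $w(b)=\lambda_I$. By \eqref{excess}, the result for double and multiple $I$, respectively, is at most
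\[
\frac{q^2}{4}\cdot\frac{18}{35}=\frac{169}{2520}<\frac{170}{2520}\le\Bigl(\frac12-\frac q2\Bigr)a,
\qquad
\frac{q^2}{3}\cdot\frac{18}{35}=\frac{169}{1890}<\frac{238}{1890}\le\Bigl(\frac12-\frac q3\Bigr)a.
\]
So the spare flows can carry everything arriving at $b^-$ on to $A$, distributed in proportion to $w$. The two ends of every unmet demand have now reached the same distribution on $A$, and we join them there. This proves Lemma~\ref{light}.\qed

\subsection{Large degrees: proof of Lemma~\ref{degree}}

Scale so that $\delta=1$, and refine so that all weights are less than $1/4$. Put
\[
t=17/30,\qquad \kappa=9/50.
\]
Let $f(S)$ be the capacity of the cut $\partial_H(S)$. The degree condition gives $f(S)\ge w(S)(1-w(S))$. We first choose a well-connected set by uncrossing, in the manner of Gomory and Hu \cite{gh}.

\begin{claim}\label{core}
There is a set $U$ with $w(U)>3/4$ and $f(U)<\kappa$, such that $w(N[u]\cap U)\ge1/2$ for all $u\in U$ and the following holds. If $\pi,\pi'\le2w$ are probability distributions on $U$, then there is a flow of value $\kappa$ from $\pi$ to $\pi'$ within the capacities of $H$.
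\end{claim}

\begin{proof}
Call $S$ \emph{large} if $w(S)\ge1/4$, and \emph{isolated} if it is large and $f(S)<\kappa$. As $\kappa<3/16$, isolated sets have weight more than $3/4$. A \emph{core} is an inclusion-minimal isolated set. By \eqref{sub}, two cores $U,U'$ are disjoint whenever $U\setminus U'$ and $U'\setminus U$ are both large.

Call an isolated set $W$ \emph{pendant} if $W=V(H)$, or if some core $U'$ is disjoint from $W$ and $f(W)\le f(Y)$ for all $W\subseteq Y\subseteq V(H)\setminus U'$. Take an inclusion-minimal pendant set $W$. For every $S$,
\begin{equation}\label{uncross}
\min\{f(W\cap S),f(W\setminus S)\}\le f(S).
\end{equation}
This is clear if $W=V(H)$. Otherwise, complementing $S$ if necessary, we may assume that $U'\setminus S$ is large. Then $f(U'\setminus S)\ge f(U')$, so $f(S\setminus U')\le f(S)$ by \eqref{sub}. Also $f(W\cup(S\setminus U'))\ge f(W)$, so $f(W\cap S)\le f(S\setminus U')$.

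The set $W$ does not contain two disjoint cores, as \eqref{uncross} applied to a minimum cut between them would give a smaller pendant set. Let $U$ be a lightest core in $W$. Suppose that $f(S)<\kappa$ and that $U\cap S$ and $U\setminus S$ are both large. By \eqref{uncross} we may assume that $W\cap S$ contains a core $U''$. Then $w(U''\setminus U)\ge w(U\setminus U'')\ge1/4$, so $U$ and $U''$ are disjoint, a contradiction.

Let $Z\subseteq U$ with $w(Z)<1/4$. As $f(U\setminus Z)\ge f(U)$, the capacity between $Z$ and $U\setminus Z$ is at least $f(Z)/2\ge3w(Z)/8$. Taking $Z=\{u\}$ gives the assertion on neighbourhoods. If $f(S)<\kappa$, then one of $U\cap S$ and $U\setminus S$ is such a set $Z$, and
\[
\kappa\,|\pi(S)-\pi'(S)|\le2\kappa\, w(Z)\le3w(Z)/8\le f(S).
\]
The same conclusion is trivial if $f(S)\ge\kappa$. The max-flow min-cut theorem now gives the flow.
\end{proof}

We use the following scheme. Take a weighting $w'\le w$ supported on $U$, with total weight $n$ and with $d(u):=w'(N[u])\ge1/2$ on its support. Take $0<\theta<1$ and numbers $0\le\tau(u)\le\theta$, and write $h=\theta n$. Split each vertex $u$ into parts $u^+,u^0,u^-$ of weights
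\[
\tau(u)w'(u),\qquad(\theta-\tau(u))w'(u),\qquad w(u)-\theta w'(u).
\]
Let $T$ consist of the parts $u^+$. Adjacent vertices of $T$ use the edge between them. Summing over ordered pairs of distinct non-adjacent vertices, put
\[
M=\sum w'(u)w'(v),\qquad D=\sum\tau(u)\tau(v)w'(u)w'(v).
\]
The unmet demands total $D/2$, and those at $u^+$ total at most $\tau(u)w'(u)\theta(n-d(u))$. We first send the unmet demand at $u^+$ to the vertices $z^-$, $z\in N[u]$, in proportion to $w'(z)$. The edges $u^+z^-$ can carry $\tau(u)w'(u)(1-\theta)d(u)$ in this way. This leaves an \emph{overflow} of at most
\begin{equation}\label{overflow}
\tau(u)w'(u)(h-d(u))_+.
\end{equation}
The parts $z^-$ span a copy of $H$ with at least $(1-\theta)^2$ times its capacities. By Claim~\ref{core}, a demand of value $x$ can be completed there using $x/\kappa$ times the capacities of $H$. Hence $T$ is routable provided that the overflow can be delivered on unused edges and
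\begin{equation}\label{need}
D\le2\kappa(1-\theta)^2.
\end{equation}
When $w'$ is the restriction of $w$ to $U$, the bound $f(U)<\kappa$ gives
\begin{equation}\label{deficit}
\sum_{u\in U}w(u)(1-d(u))_+\le\kappa,\qquad M\le n^2-n+\kappa.
\end{equation}

\medskip\noindent\textbf{Case 1: $w(U)\le21/20$.}
By \eqref{deficit}, the restriction of $w$ to $U$ satisfies $n\ge t$ and $M\le(n-t)^2$. Choose $w'\le w$ on $U$ satisfying these two inequalities with $n$ minimum. If $n=t$, its support is a clique and we are done. Otherwise $d(u)\ge t$ on the support, or we could decrease $w'(u)$. Take $\tau=\theta=t/n$. Then $w(T)=t$, there is no overflow, and $D=\theta^2M\le t^2(1-\theta)^2$, which implies \eqref{need}.

\medskip\noindent\textbf{Case 2: $w(U)>21/20$.}
Let $w'$ be the restriction of $w$ to $U$. For $h\in[t,7/10]$ put $\theta=h/n\le2/3$ and $\tau=\theta-\sigma$, where $\sigma(u)=0$ if $d(u)\ge h$, and otherwise
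\[
\sigma(u)=\min\Bigl\{\theta,\ \frac{h-d(u)}{21/20-d(u)}\Bigr\}.
\]
Below we omit the argument $u$, write $z=d-1/2\ge0$, and sum over $U$.

Send the overflow from $u^+$ to the neighbours of $u$ outside $U$, which have weight at least $1-d$. From there send it to $u^0$, and on to its destination. By \eqref{overflow}, it suffices to check, when $\tau>0$ and $d<h$, that
\[
\tau(h-d)\le\min\{\tau(1-d),\ \sigma(1-d),\ \sigma(1-\theta)d\}.
\]
The first bound is clear. The second holds because $\frac23(\frac{21}{20}-d)\le1-d$. For the third, $\sigma\ge(h-d)/(n-d)$, and so $\tau\le(1-\theta)d/(n-d)$.

Let $\ell=\sum w\sigma$, so that $w(T)=h-\ell$. For $0\le z\le1/5$ we have $\frac15-z\le\frac8{11}(\frac12-z)(\frac{11}{20}-z)$. At $h=7/10$, \eqref{deficit} therefore gives $\ell\le8\kappa/11<2/15$, and so $w(T)>t$. At $h=t$ we have $w(T)\le t$. By continuity we can fix $h$ with $w(T)=t$.

It remains to verify \eqref{need}. Put $E=\sum2zw\sigma$. Expanding $D$ and using \eqref{deficit},
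\begin{equation}\label{Dbound}
D\le\theta^2M-2\theta\sum w\sigma(n-d)+\ell^2\le t^2-\theta(t-E)+\kappa\theta^2.
\end{equation}
Since $\ell=h-t$, we have
\[
E\le\sum_{u:\,d<7/10}w\,\frac{(h-d)_+(2z+1/4)}{11/20-z}-\frac{h-t}{4}.
\]
The right-hand side is convex in $h$, so it is largest at $h=t$ or at $h=7/10$. For $z\ge0$ we have the quadratic inequalities
\[
(\tfrac1{15}-z)(2z+\tfrac14)\le0.07\,(\tfrac12-z)(\tfrac{11}{20}-z),\qquad
(\tfrac15-z)(2z+\tfrac14)\le0.26\,(\tfrac12-z)(\tfrac{11}{20}-z).
\]
With \eqref{deficit} they give $E\le\max\{0.07\kappa,\ 0.26\kappa-1/30\}<0.0135$. Now \eqref{Dbound} yields
\[
2\kappa(1-\theta)^2-D\ge\tfrac7{180}-0.167\,\theta+\tfrac9{50}\theta^2>0,
\]
because $0.167^2<0.028=4\cdot\frac7{180}\cdot\frac9{50}$. This proves Lemma~\ref{degree}.\qed

\section{Colouring dense graphs}\label{sec-dense}

Let $F_p$ be the random induced subgraph of $F$ that contains each vertex independently with probability $p$. The rounding of flows below follows the approach of Haxell and R\"odl \cite{hr} to fractional packings.

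\begin{lemma}\label{dense}
Let $C,\eta>0$ and let $k$ be sufficiently large. If $|F|\le Ck$ and $k^{-1/10}/2\le p\le1$, then $\chi(F_p)\le p(\gamma\im(F)+\eta k)$ with probability at least $1-e^{-\sqrt k}$.
\end{lemma}

\begin{proof}
Add isolated vertices so that $n=|F|=\lceil Ck\rceil$, and choose constants $\delta\ll\delta'\ll\beta\ll\eta,1/C$. Szemer\'edi's regularity lemma gives a $\delta$-regular partition into $m$ clusters of size $s$ and at most $\delta n$ exceptional vertices, where $1/\delta\le m=O(1)$. Let $H$ be the graph on the clusters in which two are adjacent if their pair is irregular or has density more than $1-\beta$. Give $H$ unit weights.

\medskip\noindent\textbf{Finding an immersion.}
Only finitely many graphs $H$ can arise. For each, fix a refinement, a routable set $T$ with $w(T)\ge\chi_f(H)/\gamma-1$, and a flow for $T$ that sends as much as possible along paths of length one. Adjacent $u,v\in T$ then send all their flow along $uv$. Indeed, if they used a longer path $P$, we could move some of that flow to $uv$, diverting another commodity from $uv$ to $P$ if necessary.

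Divide the clusters according to the refinement, and let $B$ be the resulting clique blow-up. Form a hypergraph whose vertices are the edges of $B$ and the non-adjacent pairs in the blow-up of $T$. For each flow path of length at least two, and each path of $B$ lying over it, take a hyperedge consisting of the edges of the latter and its pair of ends. Spread $s^2$ times the value of each flow path evenly over its hyperedges. After scaling by $1-O(1/s)$, this is a fractional matching. Two vertices of a hyperedge determine at least three vertices of $B$, so they lie together in hyperedges of total weight $O(1/s)$.

By Theorem~\ref{thm-kahn}, all but $o(n^2)$ pairs in the blow-up of $T$ can be joined by edge-disjoint paths in $B$, adjacent pairs using their own edge. At most $2\beta n^2$ edges of $B$ are absent from $F$, and each destroys at most one path. Lemma~\ref{clean} now gives
\begin{equation}\label{imF}
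\im(F)\ge s\chi_f(H)/\gamma-\eta k/4.
\end{equation}

\medskip\noindent\textbf{Finding a colouring.}
Random subsets of a $\delta$-regular pair, of sizes tending to infinity, form with probability $1-o(1)$ a $\delta'$-regular pair whose density differs by at most $\delta'$ (see \cite{cn,jkko}). So with probability $1-o(1)$, the graph $F_p$ has $(1\pm\delta)ps$ vertices in each cluster and at most $2\delta pn$ exceptional vertices, and each non-edge of $H$ gives a $\delta'$-regular pair of density at least $\beta/2$ in the complement of $F_p$.

Take an optimal fractional colouring of $H$ covering each vertex exactly once, and cut its sets into pieces of size at most $\lceil1/\beta\rceil$. The resulting colouring $\lambda$ has total weight at most $\chi_f(H)+\beta m$. For each $I$, remove from $F_p$ one after another $\lfloor(1-2\beta)ps\lambda_I\rfloor$ independent sets with one vertex in each cluster of $I$. The embedding lemma for regular pairs allows this, since every cluster retains a $\beta$-fraction of its vertices. The $O(\beta pn)$ remaining vertices receive colours of their own. Thus with probability $1-o(1)$,
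\[
\chi(F_p)\le p(s\chi_f(H)+\eta k/4)\le p(\gamma\im(F)+3\eta k/4),
\]
by \eqref{imF} and $\gamma\le2$. Each vertex changes $\chi(F_p)$ by at most one. By McDiarmid's inequality, the probability of exceeding this bound by $p\eta k/4$ is $\exp(-\Omega(p^2k))\le e^{-\sqrt k}$.
\end{proof}

\section{From dense graphs to all graphs}\label{sec-sparse}

Fix $0<\ep<1$. Until Section~\ref{finish}, $k$ is sufficiently large in terms of all other constants, and
\begin{equation}\label{standing}
G\text{ is $(k-1)$-edge-connected and }\im(G)<(1-\ep)k.
\end{equation}
By Theorem~\ref{thm-glw} we can fix an ordering of $V(G)$ in which each vertex $v$ has a set $N^<(v)$ of at most $8k$ earlier neighbours. In particular, every set $S$ spans at most $8k|S|$ edges.

\subsection{Many vertices linked to a root}

Qualitative statements related to the next lemma appear in \cite{dk,mw}. We need the linear dependence on $N$.

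\begin{lemma}\label{legs}
Let $\mu\le\lambda$ and $N$ be positive integers. Let $\rho$ be a vertex of a multigraph, and let $Z$ be a set of at least $12N(\lambda/\mu)^2$ other vertices, each joined to $\rho$ by at least $\mu$ edges. Suppose at least $\lambda$ edges leave every set that meets $Z$ and avoids $\rho$. Then there are $N$ vertices of $Z$ with $\lambda-\mu$ paths from each to $\rho$, all pairwise edge-disjoint.
\end{lemma}

\begin{proof}
Double all edges. By Menger's theorem it suffices to find $N$ vertices with $2(\lambda-\mu)$ paths each in the doubled graph, since the cut condition can then be halved. Lov\'asz \cite{lov} showed that in a multigraph with all degrees even, any vertex can be completely split off without changing the edge-connectivity between any two other vertices. We may therefore assume that the vertex set is $Z\cup\{\rho\}$ and that at least $2\lambda$ edges leave every non-empty subset of $Z$. Mark $2\mu$ edges from each $z\in Z$ to $\rho$.

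Choose as many vertices as possible having the required paths, and suppose there are fewer than $N$. Choose their paths with minimum total length. Call $z\in Z$ \emph{busy} if at least $\mu$ of its marked edges are used. There are at most $2\lambda N/\mu$ busy vertices. By minimality, all vertices of a path except $\rho$ and its predecessor are busy. So there are at most $4\lambda N$ incidences between used edges and non-busy vertices of $Z$.

Each unchosen vertex of $Z$ lies in a subset of $Z$ left by fewer than $2(\lambda-\mu)$ unused edges. By the second inequality in \eqref{sub}, we can cover the unchosen vertices by disjoint sets of this kind. Each set contains fewer than $2\lambda/\mu$ non-busy vertices and is left by more than $2\mu$ used edges. Hence at most $2\lambda N/\mu$ of the sets contain a busy vertex, and at most $2\lambda N/\mu$ do not. Therefore $|Z|\le N+2\lambda N/\mu+8N(\lambda/\mu)^2$, a contradiction.
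\end{proof}

It follows that
\begin{equation}\label{maxdeg}
\Delta(G)\le12k^3.
\end{equation}
Otherwise, apply Lemma~\ref{legs} to a vertex $\rho$ of maximum degree, with $\mu=1$ and $\lambda=N=k-1$. Pairing up the paths at $\rho$ gives a $K_{k-1}$-immersion.

\subsection{Embedding immersions in large expanders}

\begin{lemma}\label{expander}
For every $c>0$ there is $C$ such that $G$ has no subgraph $F$ of order $n\ge Ck$ with
\[
|\partial_F(S)|\ge\frac{ck|S|}{\log^2(3+|S|/k)}\qquad\text{for all $S\subseteq V(F)$ with $|S|\le n/2$.}
\]
\end{lemma}

\begin{proof}
Suppose $F$ exists. We may assume $c\le\ep$. Implicit constants depend only on $c$. Degrees are taken in $F$, and $\vol(S)$ is the sum of the degrees in $S$. All degrees are at least $d:=ck/2$, and $\vol(F)=\Theta(kn)$. Put $x=n/k$ and $m=\lceil\log^6x\rceil$.

\medskip\noindent\textbf{Random walks in $F$.}
Let $0<\vol(S)\le\vol(F)/2$ and $s=\min\{|S|,n-|S|\}$. Then $\vol(S)\le16ks+|\partial_F(S)|$, and so
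\begin{equation}\label{cond}
|\partial_F(S)|/\vol(S)=\Omega\bigl(1/\log^2\min\{x,\vol(S)\}\bigr).
\end{equation}
A \emph{trip} from $z$ consists of two steps of the simple random walk on $F$, followed by $m$ steps of the lazy walk. After any positive number of steps it is at a given vertex $y$ with probability at most $\deg(y)/d^2$. By \eqref{cond} and Cheeger's inequality, the lazy walk has spectral gap $\Omega(\log^{-4}x)$. Conditionally on the first step, the position after the second has density $O(x)$ with respect to the stationary distribution $\pi$. So the end of the trip is, conditionally on the first step, within $1/x$ of $\pi$ in total variation.

We also use a theorem of Morris and Peres \cite[Theorem 1]{mp}. It says that the transition probabilities of the lazy walk satisfy $p^j(z,y)\le(1+\xi)\pi(y)$ whenever
\[
j\ge1+\int_{4\min\pi}^{4/\xi}\frac{4\,du}{u\,\Phi(u)^2},
\]
where $\Phi(u)$ is the least conductance of a set of measure at most $\min\{u,1/2\}$. For $\xi=\vol(F)/v$ with $v\ge k^2$, the integral is $O(\log^5v)$ by \eqref{cond}.

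Let $q_j$ be the largest probability that step $j$ of a trip traverses a given edge. Then $q_j\le2/d^2$ for $j\ge2$. Taking $v=\exp(j^{1/6})$ above gives $q_j\le2/\vol(F)+2\exp(-j^{1/6})$ for $j\ge\log^7k$. Hence
\begin{equation}\label{heat}
k\sum_{j=2}^{m+2}jq_j=O(\zeta),\qquad\text{where }\zeta=\frac{\log^{14}k}{k}+\frac{m^2}{x}.
\end{equation}

\medskip\noindent\textbf{Choosing branch vertices.}
Delete $E(F)$ from $G$, and join a new vertex $\rho$ to each $z\in V(F)$ by $\deg(z)$ edges. This does not decrease the number of edges leaving any subset of $V(G)$. Apply Lemma~\ref{legs} with $Z=V(F)$, $\lambda=k-1$ and $\mu=\lfloor d\rfloor$. We obtain a set $T_0$ of $\Omega(n)$ vertices, each with $t:=k-1-\mu$ paths to $V(F)$, which we call its \emph{legs}. The legs may be trivial. They are edge-disjoint, they avoid $E(F)$, and at most $\deg(z)$ of them end at any $z$.

Choose a uniformly random $t$-set $T\subseteq T_0$. Give each pair in $T$ one leg of each of its vertices, using no leg twice. Extend these legs by trips as follows. The legs ending at $z$ take their first steps along distinct edges, chosen by a uniformly random injection. After that, different pairs proceed independently, and the two trips of a pair are coupled to end at the same vertex with probability at least $1-2/x$. A pair \emph{fails} if its trips end at different vertices or share an edge with a trip of another pair.

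Let $\ell_z(e)$ be the expected number of traversals of $e$ by a trip from $z$. The joint law of two trips from different pairs is at most twice the product of their laws. Fix a leg of a vertex $u$, ending at $z$, and condition on $u\in T$.

Its trip has the same first edge as another given trip of $u$ with probability at most $1/d^2$. They share an edge in any other way with probability at most $4\sum_{j\ge2}jq_j$. By \eqref{heat}, it shares an edge with some other trip of $u$ with probability $O(\zeta)$.

Each other vertex of $T_0$ lies in $T$ with probability $O(1/x)$. By stationarity, $\sum_{z'}\deg(z')\ell_{z'}(e)\le2(m+2)$ for every edge $e$. So the trip shares an edge with a trip of another vertex and another pair with probability at most
\[
O(1/x)\sum_e\ell_z(e)\sum_{z'}\deg(z')\ell_{z'}(e)=O(m^2/x).
\]
Thus in some outcome only $O(\zeta k^2)$ pairs fail, and the others are joined by edge-disjoint paths. As $t\ge(1-\ep/2)k-1$, Lemma~\ref{clean} contradicts \eqref{standing} when $C$ and $k$ are large.
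\end{proof}

\subsection{Partitions into small sets}

A \emph{$C$-tile} is a set of at most $Ck$ vertices, any two at distance at most $\log^2k$ in $G$. The next proof uses the expander extraction idea of Koml\'os and Szemer\'edi \cite{ks}.

\begin{lemma}\label{tiles}
For every $\eta>0$ there is $C$ such that every $S\subseteq V(G)$ has a partition into $C$-tiles cutting at most $\eta k|S|$ edges of $G[S]$.
\end{lemma}

\begin{proof}
Let $C$ be large. For $F\subseteq G$, let $b(F)$ be the least number of edges whose deletion leaves components of order at most $Ck$. Define the increasing function $\phi(n)=\frac\eta4\bigl(2-1/\log(3+n/k)\bigr)$. Suppose that $F$ has the least order $n$ among subgraphs with $b(F)>\phi(n)kn$. Then $n>Ck$. For $Y\subseteq V(F)$ of size $1\le s\le n/2$, minimality gives
\[
|\partial_F(Y)|\ge b(F)-b(F[Y])-b(F-Y)\ge ks(\phi(n)-\phi(s)).
\]
With $s'=\max\{s,k\}$ we have $\phi(n)-\phi(s)\ge\phi(2s')-\phi(s')=\Omega(\eta/\log^2(3+s/k))$, where the implicit constant is absolute. This contradicts Lemma~\ref{expander}. Hence $b(G[S])\le\eta k|S|/2$.

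In what remains after these deletions, repeatedly choose a vertex and remove the smallest ball around it whose edge boundary is at most $\eta/16$ times the number of edges it spans. The radius is $O(\eta^{-1}\log k)$, because until then the number of edges grows geometrically. This cuts at most $\frac\eta{16}\cdot8k|S|$ further edges.
\end{proof}

\begin{lemma}\label{random}
For every $\eta>0$ there are $C$, a random partition of $V(G)$ into $C$-tiles, and an orientation of $G$, such that $\sum_{z:\,u\to z}p_{uz}\le2\eta k$ for every $u$. Here $p_{uz}$ is the probability that the edge $uz$ is cut, and $C$ depends only on $\eta$ and $\ep$.
\end{lemma}

\begin{proof}
We first show that for any positive weights $y$ on $V(G)$ there is a partition into $C$-tiles of cost at most $\eta k\,y(V(G))$, where cutting $uz$ costs $\min\{y(u),y(z)\}$. Let $\eta_1=\eta/11$, let $C_1$ be given by Lemma~\ref{tiles} for $\eta_1$, and put $M=C_1/\eta_1$ and $R=M^{1/\eta_1}$.

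Call an edge \emph{steep} if the weights of its ends differ by a factor of at least $M$. Apply Lemma~\ref{tiles} to the set $\{y>\theta\}$. It shows that this set spans at most $\eta_1k|\{y>\theta\}|+C_1k|\{y>M\theta\}|$ steep edges. Integrating over $\theta>0$, the steep edges have total cost at most $2\eta_1k\,y(V(G))$.

Group the vertices according to the position of $\log y$ in a randomly shifted division of the line into intervals of length $\log R$. An edge that is not steep is cut with probability at most $\eta_1$, and all edges together cost at most $8k\,y(V(G))$. Now partition each group by Lemma~\ref{tiles} with parameter $\eta_1/R$. The expected total cost is at most $(2+8+1)\eta_1k\,y(V(G))$, as required.

By the minimax theorem there is a random partition, with each cut edge charged to one of its ends, in which every vertex receives at most $\eta k$ charges in expectation. Orient each edge away from an end that is charged for it at least as often as the other.
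\end{proof}

\subsection{Finishing the proof of Theorem~\ref{reduction}}\label{finish}

Suppose that $\chi(G)=k$ is large and $\im(G)<(1/\gamma-\ep)k$. We may assume that $G$ is $k$-critical. Then it is $(k-1)$-edge-connected by a theorem of Dirac \cite{dir}, so \eqref{standing} holds. Put
\[
\eta=\ep/1000,\qquad L=\lceil k^{1/10}\rceil,\qquad q=\lfloor(1-\ep/2)k/L\rfloor\ge k/(3L).
\]
Apply Lemma~\ref{random}, and let $x_U$ be the probability that the tile $U$ is a part of the random partition. Then $\sum_{U\ni v}x_U=1$ for each $v$. To obtain partitions with only local dependence, we use the device of exponential clocks (see \cite{bns}).

Assign each vertex independently and uniformly to one of $L$ batches $V_1,\dots,V_L$. For each $j$ and each tile $U$ with $x_U>0$, take an independent exponential clock of rate $x_U$. Let $U_j(v)$ be the tile containing $v$ whose $j$-th clock rings first. For every edge $uz$,
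\[
\Pr\bigl(U_j(u)\ne U_j(z)\bigr)=\frac{2p_{uz}}{1+p_{uz}}\le2p_{uz}.
\]
Give each batch its own $q$ colours. Colour each graph $G[U\cap V_j]$ with the colours of batch $j$ by a fixed rule, properly if possible. Then apply an independent uniformly random permutation to these colours. A vertex $v\in V_j$ takes the colour it has in $U_j(v)$. Call $u\in V_j$ \emph{spoiled} if it has the same colour as an out-neighbour $z$ with $U_j(z)\ne U_j(u)$.

Let $B_v$ be the event that some $G[U_j(v)\cap V_j]$ is not $q$-colourable, or that more than $121\eta k$ vertices of $N^<(v)$ are spoiled. Since $\gamma\im(G)<(1-\ep)k$, Lemma~\ref{dense} bounds the probability of the first alternative by $Le^{-\sqrt k}$. For the second, Chernoff's inequality shows that with probability at least $1-e^{-\sqrt k}$, the batches satisfy
\[
|N^<(v)\cap V_j|\le9k/L\qquad\text{and}\qquad\sum_{z\in V_j:\,u\to z}2p_{uz}\le5\eta k/L
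\]
for all $j$ and all $u\in N^<(v)$. Condition on such batches. Each $u\in N^<(v)$ is spoiled with probability at most $5\eta k/(Lq)\le15\eta$, so the expected number spoiled is at most $120\eta k$. Different batches contribute independently, each at most $9k/L$. By Hoeffding's inequality, $\Pr(B_v)\le\exp(-\Omega(L))$.

The event $B_v$ is determined by the random choices at vertices and tiles lying within distance $\log^2k+2$ of $v$. By \eqref{maxdeg}, it shares these choices with at most $\exp(O(\log^3k))$ other events. The Lov\'asz local lemma gives an outcome in which no $B_v$ occurs.

In this outcome the unspoiled vertices are properly coloured. Colour the spoiled vertices greedily, in our fixed order, with at most $121\eta k+1$ new colours. In total we use at most $Lq+121\eta k+1<k$ colours, a contradiction. This proves the first assertion.

For sharpness, fix $(H,w)$ and let $G_n$ be the clique blow-up in which $v$ is replaced by $\lfloor nw(v)\rfloor$ vertices. Then $\chi(G_n)\ge n\chi_f(H,w)-|H|$. Given a clique immersion in $G_n$ with $t_v$ branch vertices over $v$, split from each $v$ a part of weight $t_v/n$. Projecting the paths, each with value $1/n^2$, shows that these parts form a routable set. Hence $\im(G_n)\le n\im_f(H,w)$, and no constant larger than $1/\gamma$ is possible.\qed

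\end{document}
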